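\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sh}{\mathsf{S}}
\newcommand{\fV}{\mathsf{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

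\begin{document}

\title[Ising transfer operators on surfaces]{Discrete holomorphicity and the scaling limit of Ising transfer operators on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the transfer operators of the Ising model on square-tiled surfaces of any genus, with any corners and conical singularities.

These operators are finite sums of Gaussian operators determined by s-holomorphic Cauchy data. We prove that at the critical point, after division by a local factor, they converge in trace norm. The limits act on fermionic Fock spaces, satisfy Segal's gluing rule, and are conformally covariant.

We also obtain the asymptotics of the critical partition function on every such surface, including the constant term. This proves the Cardy--Peschel formula for the model. The main tool is a norm resolvent estimate comparing the Kac--Ward and Dirac operators.
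\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hongler, Kyt\"ol\"a and Zahabi \cite{HKZ} proved that the Ising transfer matrix of a strip is, up to a constant, the second quantization of the row-to-row continuation of s-holomorphic functions. They asked whether the states of the transfer matrix formalism can be built in s-holomorphic terms for general geometries, in a way that survives the scaling limit.

In this paper we extend their theorem from the strip to all square-tiled surfaces, and we take its scaling limit, including the constant. The outcome is a conformal field theory in the sense of Segal \cite{Seg}, defined on these surfaces and obtained directly from the lattice model.

\subsection{Ising model on square-tiled surfaces}

A \emph{square-tiled surface} $\Sigma$ is a compact oriented surface made of finitely many unit squares, called tiles, glued along their sides. We take $\Sigma$ connected; all our constructions are multiplicative under disjoint unions. If the total angle at a vertex $p$ is $\theta_p$, we set
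\begin{equation}\label{eq:zeta}
\begin{aligned}
a_p&=\frac{\theta_p}{2\pi},&\zeta_p&=\frac1{12}\Big(a_p-\frac1{a_p}\Big)&&\text{if }p\notin\partial\Sigma,\\
a_p&=\frac{\theta_p}{\pi},&\zeta_p&=\frac1{24}\Big(a_p-\frac1{a_p}\Big)&&\text{if }p\in\partial\Sigma.
\end{aligned}
\end{equation}
The vertex is \emph{singular} if $a_p\ne1$.

The boundary, which may be empty, is divided into \emph{cuts} and \emph{walls}, each a union of sides of tiles. A cut is either a straight boundary circle with a base vertex, or a straight interval that meets a wall at a right angle at both ends. Each wall has a label $+$ or $-$, and each cut is declared incoming or outgoing. We parametrize a cut by arc length $x\in[0,L]$, from left to right when $\Sigma$ is drawn below an outgoing cut and above an incoming one. The \emph{type} of a cut consists of its length, its topology and, for an interval, the labels at its ends.

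We call $\Sigma$ \emph{collared} if it arises from another such surface $\Sigma^\circ$ by attaching a row of tiles to each cut. Any surface becomes collared when its tiles are subdivided $3\times3$.

Divide each tile into $n^2$ \emph{faces} of side $\delta=1/n$. A spin configuration assigns $\pm1$ to the vertices of the resulting graph and agrees with the labels on the walls. Its weight is $\alpha^{|\gamma|}$, where $\alpha=e^{-2\beta}$ and $|\gamma|$ counts the edges joining opposite spins, an edge on a cut counting $\frac12$. The critical point $\beta_c$ corresponds to $\alpha_c=\sqrt2-1$.

\subsection{Transfer matrix and discrete holomorphicity}

\subsubsection{Transfer operators}

Let $\sS_n(c)$ be the real Hilbert space with orthonormal basis $(\mathbf e_\sigma)$ indexed by the spin configurations on a cut $c$. Summing the weights over the spins off the cuts gives the matrix elements of the \emph{transfer operator}
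\[
T_n(\Sigma):\bigotimes_{c\text{ incoming}}\sS_n(c)\to\bigotimes_{c\text{ outgoing}}\sS_n(c).
\]
Gluing an outgoing cut to an incoming cut of the same type corresponds to a partial trace. If there are no cuts, $T_n(\Sigma)$ is the partition function $Z_n(\Sigma)$. A single row of faces gives the usual transfer matrix $V$, up to an explicit scalar.

\subsubsection{Earlier work}

The fermionic description of $V$ goes back to Kaufman \cite{Kau}. The theorem of \cite[Section 3.5]{HKZ} expresses it through s-holomorphicity \cite{CS}, for a strip of fixed width. That paper also introduces discrete Riemann Poincar\'e--Steklov (RPS) operators, whose continuum versions are studied in \cite{HP}.

The closest scaling limit result known to us is due to Ameen, Kyt\"ol\"a, Park and Radnell \cite{AKPR,AKP}. They treat the strip and the slit-strip, and prove that each normalized matrix element of the slit-strip in the transfer matrix eigenbases converges. Their work is modelled on Segal's picture, and a third part is announced there which identifies the limits with the structure constants of a vertex operator algebra. Correlation functions converge in general planar domains \cite{CHI}. In the continuum, free fermion amplitudes are constructed from Hardy spaces in \cite{Seg,Ten}.

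For partition functions, Cardy and Peschel \cite{CP} predicted a universal logarithmic contribution from each corner and cone. Exact solutions cover special shapes, such as tori \cite{FF} and rectangles \cite{Bax}. In genus two, Costa-Santos and McCoy \cite{CM} found numerically that the relative weights of the spin structures tend to ratios of theta constants; see also the discussion in \cite{Cim2}. For the discrete Laplacian, expansions on general polygons and flat surfaces are theorems \cite{Ken,Fin,IK,Gre}.

\subsection{Main results}

\subsubsection{Transfer operators and Cauchy data}

Our starting point is an exact formula. Here $s$ is a spin structure on $\Sigma$, and $K_s$ and $U_s$ are the associated Kac--Ward and RPS operators.

\begin{thm*}[Proposition \ref{prop:gauss} and Theorem \ref{thm:exact} in Section \ref{sec:clifford}]
At any $\beta$, a Jordan--Wigner isometry turns $T_n(\Sigma)$ into a parity projection of a signed average of vectors $\Psi_s$. Each $\Psi_s$ is annihilated by the Cauchy data of s-holomorphic spinors. For $\beta\ge\beta_c$,
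\[
\Psi_s=(\det K_s)^{1/2}\exp\Big(\tfrac12\sum_{e,e'}(U_s)_{ee'}\,\xi_e\xi_{e'}\Big).
\]
\end{thm*}

This is a form of the Kac--Ward and Pfaffian identities \cite{Cim1,Cim3,Lis1,CCK}, and its ingredients are known. The new results are the next two.

\subsubsection{Partition functions}

Given constants $\mathsf f,\mathsf g$, and constants $\kappa_p>0$ depending only on $\theta_p$ and on whether $p\in\partial\Sigma$, set
\begin{equation}\label{eq:N}
N_n(\Sigma)=\exp\big(\mathsf f\,|\Sigma|\,n^2+\mathsf g\,|\mathrm{walls}|\,n\big)\prod_p\kappa_p\,n^{-\zeta_p/2}.
\end{equation}
The product is over the singular vertices other than the ends of cuts, so $N_n$ is multiplicative under gluing. Let $D_s$ be the Dirac operator with Riemann boundary values (Section \ref{sub:dirac}). Let $\mathcal Z_s(\Sigma)=(\det D_s^*D_s)^{1/4}$, where the determinant is zeta-regularized and is zero if $D_s$ has a kernel.

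\begin{thm*}[Theorem \ref{thm:Z} in Section \ref{sub:det}]
There are constants $\mathsf f,\mathsf g,\kappa_p$ such that at $\beta=\beta_c$, for every $\Sigma$ without cuts and some $\eps=\eps(\Sigma)>0$,
\[
\frac{Z_n(\Sigma)}{N_n(\Sigma)}=m_\Sigma\Av_s\big[\epsilon_s\,\mathcal Z_s(\Sigma)\big]+O(n^{-\eps}).
\]
Here $\Av_s$ is the average over spin structures, $m_\Sigma=2$ if $\Sigma$ is closed and $m_\Sigma=1$ otherwise, and $\epsilon_s$ is the product of a factor $-1$ for each minus wall along which $s$ is Ramond.
\end{thm*}

A corner of angle $\theta$ thus contributes $\frac1{48}(\frac\pi\theta-\frac\theta\pi)\log n$ to $\log Z_n$, which is the Cardy--Peschel term for central charge $\frac12$. Corollary \ref{cor:theta} gives the theta constant ratios in every genus.

\subsubsection{Scaling limit of transfer operators}

To each type of cut we attach a Hilbert space $\sH(c)$ with a Hamiltonian $\mathsf H_c$. For an interval, $\sH(c)$ is a parity sector of a Fock space. For a circle, it is the sum of the even parts of a Neveu--Schwarz and a Ramond Fock space. The eigenmodes of s-holomorphic continuation define isometries $J_n:\sS_n(c)\to\sH(c)$, which depend only on the type of $c$.

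\begin{thm*}[Theorem \ref{thm:main} in Section \ref{sec:limit}]
Let $\beta=\beta_c$. For every collared square-tiled surface,
\[
N_n(\Sigma)^{-1}J_nT_n(\Sigma)J_n^*\longrightarrow T(\Sigma)\qquad\text{in trace norm.}
\]
The limits respect gluing, equal $e^{-t\mathsf H_c}$ on rectangles and cylinders of height $t$, and depend only on the conformal class of $\Sigma$ up to a positive factor. They are given explicitly by the Hardy spaces of holomorphic spinors on $\Sigma$ and by Dirac determinants.
\end{thm*}

Compared with \cite{AKPR,AKP}, the geometry is arbitrary, closed cuts and hence the bulk spin sector are included, the convergence is in trace norm, and the normalization is local.

\subsubsection{Method and scope}

Lis \cite{Lis2} showed that the critical Kac--Ward transition matrix is a contraction. We use this to view $K_s$ as an upwind finite volume scheme for the Dirac equation. A duality estimate of the kind familiar for such schemes (compare \cite{JP}) then gives norm resolvent convergence at a power rate, with no regularity theory for s-holomorphic functions. The passage from spectra to determinants follows the heat trace strategy of \cite{IK,Gre}.

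The scaling limits here concern the critical square lattice with fixed boundary conditions. We do not treat free walls or near-critical limits, and we obtain no rate in Theorem \ref{thm:main}.

\section{S-Holomorphicity and Riemann Boundary Values}

All Hilbert spaces are real, and $\bC$ carries the inner product $\re(z\bar w)$. Constants may depend on $\Sigma$, and the exponent $\eps>0$ may decrease from line to line. Until the last step of Section \ref{sec:limit}, all cuts are taken to be outgoing, so that $T_n(\Sigma)$ is a vector.

\subsection{Spinors}

A spin structure $s$ is a holomorphic square root of the canonical bundle of $\Sigma$. Spin structures form a torsor over $H^1(\Sigma;\bZ/2)$. We fix one and often omit it from the notation. Its sections are called spinors, and are written $G\,(\mathrm dz)^{1/2}$ in a flat coordinate $z$.

A unit tangent vector $u$ determines the real line $\ell_u=\{G:G^2u\ge0\}$. We have $\ell_{-u}=i\ell_u$, and the orthogonal projection onto $\ell_u$ is $\pr_uG=\frac12(G+\bar u\bar G)$. Along a smooth curve with tangent $u$, the unit vectors of $\ell_u$ are transported by continuity. A closed curve thus has a holonomy $h=\pm1$. It is called \emph{Neveu--Schwarz} if $h=-1$ and \emph{Ramond} if $h=1$. A curve that bounds a disc is Neveu--Schwarz, even if the disc contains singular vertices.

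Let $\nu$ be the outward unit normal. A spinor has \emph{Riemann boundary values} where it lies in $\ell_\nu$. Along each cut we choose a unit section $\eta$ of $\ell_\nu$, continuous on $(0,L)$. The \emph{Cauchy data} of a spinor $F$ is the complex function $f$ on the cuts given by $F=f\eta$.

\subsection{S-holomorphicity and the Kac--Ward operator}

For a face $v$ and one of its four axis directions $u$, let $e(v,u)$ be the side of $v$ with outward normal $u$. A spinor $F$ on the midpoints of edges has incoming and outgoing components
\[
X(v,u)=\pr_uF(e(v,-u)),\qquad X'(v,u)=\pr_uF(e(v,u)).
\]
Use the basis vector $\eta_j=e^{-i\pi j/4}$ of $\ell_{i^j}$. Then $X(v,\cdot)$ becomes a real sequence with $x_{j+4}=-x_j$. Set
\[
(Mx)_j=\alpha\,(x_{j-1}+x_j+x_{j+1}).
\]
We call $F$ \emph{s-holomorphic} if $X'=MX$ on every face. Taking differences in $j$, this is equivalent to $x'_j+\alpha x_{j+2}=x'_{j+1}+\alpha x_{j-1}$. These are the (massive) s-holomorphicity equations of \cite[Section 2]{HKZ} for the function $e^{i\pi/4}F$. On a horizontal cut that function is our $f$.

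Let $\sX_n$ be the space of all families $X(v,u)\in\ell_u$, with $\|X\|^2=\delta^2\sum|X(v,u)|^2$. It is the subspace of piecewise constant sections in $\sX=L^2(\Sigma;\bigoplus_u\ell_u)$. Define the shift $\sh$ by $(\sh X)(v,u)=X(v-\delta u,u)$, or $0$ if $e(v,-u)\subset\partial\Sigma$. The \emph{Kac--Ward operator} is
\[
K=1-\sh M .
\]
An s-holomorphic spinor is the same thing as an $X$ for which $KX$ is supported on the components entering through $\partial\Sigma$. These components of $KX$ equal $\pr_{-\nu}F$.

If $K$ is invertible, we can therefore prescribe $y=\im f$ on the cuts and Riemann boundary values on the walls. The resulting map $U_n:y\mapsto\re f$ is the \emph{RPS operator}.

Let $\iota$ be the isometry $G\mapsto(2^{-1/2}\pr_uG)_u$ from $L^2$ spinors to $\sX$, and let $\Pi=\iota\iota^*$. We write $\|MX\|_\partial$ for the $L^2(\partial\Sigma)$ norm of the components of $MX$ leaving through the boundary.

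\begin{lem}\label{lem:energy}
At $\beta=\beta_c$ we have $M=\Pi-\alpha_c^2(1-\Pi)$, and with $Y=(1-\Pi)X$,
\begin{equation}\label{eq:energy}
(1-\alpha_c^4)\|Y\|^2+\delta\|MX\|_\partial^2=\|X\|^2-\|\sh MX\|^2\le2\ip{KX}{X}.
\end{equation}
The operator $K$ is invertible if $\beta>\beta_c$, or if $\beta=\beta_c$ and $\partial\Sigma\neq\emptyset$.
\end{lem}

\begin{proof}
The symmetric matrix $M$ has eigenvectors $e^{\pm i\pi j/4}$ and $e^{\pm3i\pi j/4}$, with eigenvalues $\alpha(1+\sqrt2)$ and $\alpha(1-\sqrt2)$. The first pair spans the range of $\iota$. This gives the formula for $M$, and shows that $\|M\|<1$ for $\beta>\beta_c$.

The shift preserves all components except those leaving $\Sigma$, which gives the equality in \eqref{eq:energy}. The two sides of the inequality differ by $\|KX\|^2$.

If $KX=0$ at $\beta_c$, then $Y=0$ and $\|MX\|_\partial=0$. So $X=\iota G$ and $X=\sh X$. It follows that $G$ is the same on adjacent faces and vanishes on faces along the boundary.
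\end{proof}

\subsection{Spectral splitting of the propagator}

Let $\beta=\beta_c$, and attach a row of faces to a cut $c$, with Riemann boundary values at its ends if $c$ is an interval. Lattice Cauchy data $f$ on $c$ extend uniquely through the row, and we write $Pf$ for the data on top. By \cite[Section 2.4]{HKZ},
\begin{align*}
Pf(x)={}&2f(x)-\sqrt2\,\bar f(x)-\tfrac{1+i}2f(x-\delta)-\tfrac{1-i}2f(x+\delta)\\
&+\tfrac1{\sqrt2}\big(\bar f(x-\delta)+\bar f(x+\delta)\big).
\end{align*}
At the left end of an interval the missing neighbour is dropped, and $2f-\sqrt2\bar f$ is replaced by $(1+\frac1{\sqrt2})f+b\bar f$, where $b=-\frac{\sqrt2+1}2+i\frac{\sqrt2-1}2$. At the right end the same holds with $\bar b$. On a circle, $f$ is antiperiodic or periodic according to the holonomy.

Put $f^\dagger=i\bar f$. Then $P$ is symmetric and positive, and $P^{-1}f=(Pf^\dagger)^\dagger$. For intervals this is in \cite[Section 2.5]{HKZ}, and for circles it follows from the matrix in the next proof.

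List the following \emph{modes} $f_k$ in order of increasing frequency $\mu_k$:
\begin{itemize}
\item Interval: $L^{-1/2}e^{-i\pi/4}e^{i\mu x}$, with $\mu\in\frac\pi L\{\frac12,\frac32,\dots\}$.
\item Neveu--Schwarz circle: $L^{-1/2}e^{i\mu x}$ and $iL^{-1/2}e^{i\mu x}$, with $\mu\in\frac{2\pi}L\{\frac12,\frac32,\dots\}$.
\item Ramond circle: the same with $\mu\in\frac{2\pi}L\{1,2,\dots\}$, and the constant $L^{-1/2}$, with $\mu=0$.
\end{itemize}
In each case $(f_k,f_k^\dagger)_k$ is an orthonormal basis of $L^2([0,L];\bC)$. We regard lattice data as piecewise constant functions.

\begin{lem}\label{lem:modes}
The lattice Cauchy data on $c$ have an orthonormal basis $(f_{n,k},f_{n,k}^\dagger)_k$ with $Pf_{n,k}=e^{-\omega_{n,k}}f_{n,k}$ and $0\le\omega_{n,1}\le\omega_{n,2}\le\cdots$. For each $k$ we have $n\omega_{n,k}\to\mu_k$ and $f_{n,k}\to f_k$ in $L^2$. The span of the $f_{n,k}^\dagger$ contains no non-zero real function.
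\end{lem}

\begin{proof}
On a circle, write $f=Ae^{i\mu x}+\overline{A'}e^{-i\mu x}$ with $0<\mu\delta<\pi$. Then $P$ acts on $(A,A')$ by
\[
\begin{pmatrix}2-\cos\mu\delta-\sin\mu\delta&-\sqrt2(1-\cos\mu\delta)\\-\sqrt2(1-\cos\mu\delta)&2-\cos\mu\delta+\sin\mu\delta\end{pmatrix}.
\]
The eigenvalues are $e^{\pm\omega}$ with $\cosh\omega=2-\cos\mu\delta$, and the contracting eigenvector tends to $(1,0)$ as $\delta\to0$. The values $\mu\delta=0,\pi$, when they occur, give $\omega=0$ and $\cosh\omega=3$.

For an interval the calculation is that of \cite{AKPR}, which we recall. The operator $P+P^{-1}-2$ preserves the functions with values in $e^{-i\pi/4}\bR$, and those with values in $e^{i\pi/4}\bR$. On each of these spaces it is the graph Laplacian of a path, plus a potential $2\alpha_c$ at one end. Its eigenspaces are spanned by $e^{-i\pi/4}\cos\mu x$ and $e^{i\pi/4}\cos\mu(L-x)$, where $\cot\mu L=\sqrt2\tan(\mu\delta/2)$. The $k$th root tends to $\pi(k-\frac12)/L$. On such an eigenspace $P$ has eigenvalues $e^{\pm\omega}$ as above. Away from the ends, $(P-P^{-1})/2\delta$ acts there as $i\partial_x+O(\delta)$. This identifies the limit of the contracting eigenvector.

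Finally, for real $f$ the formula for $P$ gives
\[
\delta^{-1}\ip f{(P-P^{-1})f}=-\sqrt2\sum_x\big(f(x+\delta)-f(x)\big)^2-\sum_{x\text{ an end}}f(x)^2.
\]
The left side is non-negative on the span of the $f^\dagger_{n,k}$. A real function in that span must therefore be a constant on a Ramond circle. But then it is a multiple of $f_{n,1}$, and so it vanishes.
\end{proof}

\section{Transfer Operators, Clifford Algebra and Gaussian States}\label{sec:clifford}

\subsection{Clifford generators and contraction}

To a side $e$ of a face, with a unit vector $\eta_e\in\ell_\nu$, attach a generator $\xi_e$ of an exterior algebra. The generator changes sign with $\eta_e$, and the monomials are orthonormal. Let $\partial_e$ be the adjoint of multiplication by $\xi_e$, and set
\[
\phi_e(f\eta_e)=(\re f)\,\xi_e+(\im f)\,\partial_e .
\]
For lattice Cauchy data $f$, let $\phi(f)=\delta^{1/2}\sum_e\phi_e(f(e)\eta_e)$. Then
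\begin{equation}\label{eq:car}
\phi(f)^*=\phi(f^\dagger),\qquad\phi(f)\phi(g)^*+\phi(g)^*\phi(f)=\ip fg .
\end{equation}

For one face, with generators $\xi_j$ corresponding to $\eta_j$, put
\[
\Psi_v=\exp\Big(\alpha\sum_{0\le j<k\le3}\xi_j\xi_k\Big)=1+\alpha\sum_{j<k}\xi_j\xi_k+\alpha^2\xi_0\xi_1\xi_2\xi_3 .
\]
This is invariant under $j\mapsto j+1$, so $\partial_j\Psi_v=\alpha(\xi_{j+1}+\xi_{j+2}+\xi_{j+3})\Psi_v$. The value of $F$ on side $j$ is $(x_j'-ix_{j+2})\eta_j$. Hence
\begin{equation}\label{eq:face}
\sum_j\phi_j(F)\,\Psi_v=0\qquad\text{if $F$ is s-holomorphic on $v$.}
\end{equation}

When two sides $e,e'$ are glued, choose $\eta_{e'}=i\eta_e$ and define the contraction
\[
C_{ee'}(\Phi_0+\xi_e\Phi_1+\xi_{e'}\Phi_2+\xi_e\xi_{e'}\Phi_3)=\Phi_0+\Phi_3,
\]
where the $\Phi_i$ do not contain $\xi_e$ or $\xi_{e'}$. On a wall, let $C_e$ be the map that sets $\xi_e=0$. Directly from the definitions,
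\begin{equation}\label{eq:contr}
C_{ee'}\big(\phi_e(F)+\phi_{e'}(F)\big)=0,\qquad C_e\,\phi_e(F)=0\ \text{ if }F\in\ell_\nu .
\end{equation}

\subsection{The state of a surface}

Apply all the contractions to $\prod_v\Psi_v$. The result $\Psi_s=\Psi_{s,n}(\Sigma)$ is an even element of the exterior algebra of the cut edges. Denote its constant term by $Z_s=Z_{s,n}(\Sigma)$.

A \emph{contour} is a set $\gamma$ of dual edges, and of half-edges ending on cuts, with even degree at every face. Resolve it into disjoint smooth loops and arcs. Give a loop of holonomy $h$ the weight $-h$. Give an arc from $e$ to $e'$ the weight $\xi_e\xi_{e'}$, where $\eta_{e'}$ is the transport of $-i\eta_e$ along the arc. Let $w_s(\gamma)$ be the product of these weights.

\begin{prop}\label{prop:gauss}
The following hold for all $\beta>0$.
\begin{enumerate}
\item $\Psi_s=\sum_\gamma\alpha^{|\gamma|}w_s(\gamma)$. The weight $w_s(\gamma)$ is unchanged when the dual cycle around an interior vertex is added to $\gamma$ modulo $2$.
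\item $\phi(f)\Psi_s=0$ if $f$ is the Cauchy data of an s-holomorphic spinor with Riemann boundary values on the walls.
\item $Z_s^2=\det K$. If this is non-zero, then $U_n$ is antisymmetric and $\Psi_s=Z_s\exp\big(\frac12\sum(U_n)_{ee'}\xi_e\xi_{e'}\big)$.
\item $Z_s\ge0$ for $\beta\ge\beta_c$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The expansion holds for one face. There the two resolutions of the four half-edges have the same weight, since $\xi_0\xi_1\cdot\xi_2\xi_3=\xi_0\xi_3\cdot\xi_1\xi_2$. A contraction either joins two arcs, through $\xi_a\xi_e\cdot\xi_{e'}\xi_b\mapsto\xi_a\xi_b$, or closes an arc, through $h\,\xi_{e'}\xi_e\mapsto-h$. So the expansion holds for $\Sigma$. It follows too that $w_s$ is unchanged by isotopies, by reconnections of adjacent strands, and by adding a loop that bounds a disc. Adding a dual cycle is a sequence of such moves.

(2) Sum \eqref{eq:face} over the faces and use \eqref{eq:contr}.

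(3) Suppose $K$ is invertible. By (2), $\phi(U_ny+iy)\Psi_s=0$ for all real $y$. These equations determine $\Psi_s$ degree by degree from its constant term. If $Z_s\neq0$, the anticommutators of these operators must vanish. So $U_n$ is antisymmetric, and the stated exponential solves the equations.

The identity $Z_s^2=\det K$ is polynomial in $\alpha$, so we may take $\alpha$ small. Glue the faces one pair of sides at a time, treating all unglued sides as cut edges. Initially both sides of the identity are $1$. Gluing $e$ to $e'$ multiplies the constant term by $1+U_{ee'}$. It also feeds the outputs back as inputs, by $y_e=(Uy)_{e'}$ and $y_{e'}=-(Uy)_e$. On the span of $e,e'$ this feedback is the scalar $-U_{ee'}$, so $\det K$ is multiplied by $(1+U_{ee'})^2$.

(4) The polynomial $Z_s$ equals $1$ at $\alpha=0$, and has no zero in $[0,\alpha_c)$ by (3) and Lemma \ref{lem:energy}.
\end{proof}

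\subsection{From contours to spins}

For a configuration $\sigma$ on a cut, let $\xi_\sigma$ be the product of the $\xi_e$ over the edges joining opposite spins, in order of decreasing $x$. Define the Jordan--Wigner isometry $j$ on $\sS_n(c)$ by
\[
j\mathbf e_\sigma=\xi_\sigma\quad\text{(interval)},\qquad j\mathbf e_\sigma=2^{-1/2}\big(\xi_\sigma\oplus\sigma(0)\,\xi_\sigma\big)\quad\text{(circle)}.
\]
For a circle, the two summands are the Neveu--Schwarz and Ramond exterior algebras, and the range of $j$ is the sum of their even parts. For an interval, the range is the even part if the labels agree and the odd part otherwise. Fix an order of the cuts, and let $\varpi$ be the projection onto the range of $\bigotimes j$.

\begin{thm}\label{thm:exact}
If $\Sigma$ has $r$ circular cuts, then
\[
\Big(\bigotimes j\Big)T_n(\Sigma)=m_\Sigma\,2^{r/2}\Av_s\big[\epsilon_s\,\varpi\,\Psi_s\big].
\]
The signs $\epsilon_s$ depend on $s$, the labels, the sections $\eta$ and the order of the cuts, but not on $n$. If there are no cuts, they are the signs described in the introduction.
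\end{thm}

\begin{proof}
Fix the boundary spins $\sigma$, and let $\gamma_\sigma$ be the domain walls of their extension by $+$ to the interior. Let $\gamma$ have the same ends as $\gamma_\sigma$. Changing $s$ by $\chi\in H^1(\Sigma;\bZ/2)$ multiplies $\ip{w_s(\gamma)}{w_s(\gamma_\sigma)}$ by $(-1)^{\chi(\gamma+\gamma_\sigma)}$. So the average over $s$ vanishes unless $\gamma+\gamma_\sigma$ is null-homologous. In that case the average is $1$ by Proposition \ref{prop:gauss}(1), and $\gamma$ comes from exactly $m_\Sigma$ extensions of $\sigma$. Therefore
\[
\ip{T_n(\Sigma)}{\mathbf e_\sigma}=m_\Sigma\Av_s\ip{\Psi_s}{w_s(\gamma_\sigma)}.
\]

The curves of $\gamma_\sigma$ run along the minus stretches of $\partial\Sigma$. Suppose a stretch goes from $e$ to $e'$ in the positive direction of the boundary. Its arc turns by $-\pi$ relative to the normal, so it has weight $\xi_e\xi_{e'}$ when $\eta$ is continued along the stretch. Hence a boundary component of holonomy $h$ contributes the ordered product of its generators, read from any starting vertex, times $-h$ if the spin at that vertex is $-$.

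For a circular cut, start at the base vertex. This gives $\xi_\sigma$ in the Neveu--Schwarz case and $\sigma(0)\xi_\sigma$ in the Ramond case. On the other components, start on a wall. Reordering the interval cuts and passing to the chosen sections $\eta$ produces signs that depend only on the parity of the number of generators on each cut. These parities are fixed by the labels.
\end{proof}

\subsection{Fock representation of a row}

Let $\beta=\beta_c$. Attaching a row of faces to $c$ and contracting defines an operator $\fV$ on the exterior algebra of $c$, for each holonomy. Equations \eqref{eq:face} and \eqref{eq:contr} give $\fV\phi(f)=\phi(Pf)\fV$.

We also have $\fV j=jV$. Indeed, given the spins $\sigma$ below the row, the contours $\gamma$ in the row with the correct lower ends correspond bijectively to the spins $\sigma'$ above it. Proposition \ref{prop:gauss}(1) gives $w_s(\gamma_\sigma\cup\gamma)=w_s(\gamma_{\sigma'})$.

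By \eqref{eq:car} there is a unit vector $\Omega_n$, unique up to sign, that is annihilated by all the $\phi(f_{n,k}^\dagger)$. By the last assertion of Lemma \ref{lem:modes}, the span of the $f_{n,k}^\dagger$ is a graph over the imaginary functions. So $\Omega_n$ is a multiple of the exponential of a quadratic form, and is even.

The vector $\fV\Omega_n$ is annihilated by the same operators. Hence
\begin{equation}\label{eq:row}
\fV\,\phi(f_{n,k_1})\cdots\phi(f_{n,k_r})\Omega_n=\Lambda_n\,e^{-\omega_{n,k_1}-\dots-\omega_{n,k_r}}\,\phi(f_{n,k_1})\cdots\phi(f_{n,k_r})\Omega_n
\end{equation}
for a scalar $\Lambda_n$. This scalar is an eigenvalue of the positive definite matrix $V$, taken with equal labels for an interval. In particular $\fV$ is symmetric and $\Lambda_n>0$. For intervals, \eqref{eq:row} is the theorem of \cite{HKZ}.

\section{Convergence to the Dirac Operator}

From now on $\beta=\beta_c$. In this section the operators $K$ and $D$ treat the whole boundary in the same way.

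\subsection{The Dirac operator}\label{sub:dirac}

In flat coordinates set $DG=2\overline{\bar\partial G}$. Green's formula reads
\begin{equation}\label{eq:green}
\ip{DG}H+\ip G{DH}=\re\oint_{\partial\Sigma}GH\nu\,|\mathrm dz| .
\end{equation}
To specify the domain, choose a smooth conformal metric, using the coordinate $w=z^{1/a_p}$ near a singular vertex $p$. The flat metric is $\rho^2$ times the smooth one, with $\rho\asymp|w|^{a_p-1}$. In particular $\rho\in L^{r_0}$ for some $r_0>2$.

In the smooth metric, a spinor has component $g=\rho^{1/2}G$, and the corresponding operator satisfies $D_0g=\rho^{3/2}DG$. Let $\Dom D$ consist of the $G$ with Riemann boundary values on $\partial\Sigma$ such that $g\in W^{1,4/3}$ and $DG\in L^2$. The condition $g\in W^{1,4/3}$ is conformally invariant. It gives $g\in L^4$ and a boundary trace in $L^2$, which is enough for \eqref{eq:green}.

\begin{lem}\label{lem:dirac}
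The operator $B=iD$ is skew-adjoint. The adjoint $D^*$ acts as $-2\overline{\bar\partial H}$ on $i\Dom D$, and $(1+D)^{-1}$ and $(1+D^*)^{-1}$ are contractions. For some $q\in(\frac43,2)$, the graph norms of $D$ and $D^*$ control the $W^{1,q}$ norm in the flat metric. The operator $D^*D=-B^2$ has eigenvalues $\lambda_j\ge cj^c-C$ for some $c>0$. If $\partial\Sigma\neq\emptyset$, then $D$ is invertible.
\end{lem}

\begin{proof}
The operator $B_0=iD_0$ with Riemann boundary values is an elliptic boundary problem, and is formally skew-adjoint by \eqref{eq:green}. So it is Fredholm of index zero from $W^{1,r}$ to $L^r$, for $1<r<2$. Multiplication by $\rho$ is compact between these spaces.

For $r\ge\frac43$, the operators $B_0\pm\rho$ are injective, since $\ip{B_0g}g=0$. Hence they are bijective. The equation $(B\pm1)G=H$ reads $(B_0\pm\rho)g=\rho^{3/2}H$. For $H\in L^2$ of the flat metric, the right side lies in $L^r$ with $\frac1r=\frac12+\frac1{2r_0}<\frac34$. So $B\pm1$ are onto, $B$ is skew-adjoint, and the graph norm controls $\|g\|_{W^{1,r}}$.

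The formula for $D^*$ follows. By \eqref{eq:green}, $2\ip{DG}G=\oint|G|^2$, and likewise for $D^*$. This gives the contractions. It also shows that an element of the kernel vanishes on $\partial\Sigma$, and hence everywhere if $\partial\Sigma\ne\emptyset$.

Near a singular vertex,
\[
\int|\nabla G|^q\le C\int\rho^{2-3q/2}\big(|\nabla g|+|g|/|w|\big)^q ,
\]
with the left side in the flat metric and the right side in the smooth one. Hardy's inequality bounds $|g|/|w|$ in $L^r$. H\"older's inequality then bounds the right side for $q$ slightly larger than $\frac43$.

Finally, approximation by piecewise constant functions shows that the embedding $W^{1,r}\subset L^4$ has approximation numbers $O(j^{-c})$. This gives the bound on $\lambda_j$.
\end{proof}

\subsection{A discrete Green formula}

Set $D_n=2nK$. For a spinor $H\in W^{1,q}$, let $H_e$ be its mean over the edge $e$, and define $\Phi,\Phi'\in\sX_n$ by
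\[
\Phi(v,u)=2^{-1/2}\pr_uH_{e(v,-u)},\qquad\Phi'(v,u)=2^{-1/2}\pr_uH_{e(v,u)}.
\]
On a face, the Poincar\'e--Sobolev inequality gives $\|H-H_e\|_{L^2(v)}\le C\delta^{2-2/q}\|\nabla H\|_{L^q(v)}$. Since $q\le2$, we can sum the squares over the faces. With $\eps=\frac32-\frac2q>0$ this yields
\begin{equation}\label{eq:interp}
\|\Phi-\iota H\|+\|\Phi'-\iota H\|\le C\delta^{1/2+\eps}\|H\|_{W^{1,q}}.
\end{equation}

\begin{lem}\label{lem:green}
For $X\in\sX_n$ and $Y=(1-\Pi)X$,
\[
\ip{D_nX}\Phi=\ip{\iota^*X}{-2\overline{\bar\partial H}}+\sqrt2\,\ip{MX}H_{\partial}+O\big(\delta^{\eps-1/2}\|Y\|\,\|H\|_{W^{1,q}}\big).
\]
The boundary term is the $L^2(\partial\Sigma)$ inner product of $H$ with the components of $MX$ leaving $\Sigma$.
\end{lem}

\begin{proof}
By the definition of the shift,
\[
\ip{KX}\Phi=\ip X\Phi-\ip{MX}{\Phi'}+2^{-1/2}\delta\,\ip{MX}H_\partial .
\]
Insert $X=\Pi X+Y$ and $MX=\Pi X-\alpha_c^2Y$. The first two terms become
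\[
\ip{\iota^*X}{\iota^*(\Phi-\Phi')}+\ip Y{\Phi+\alpha_c^2\Phi'}.
\]
On a face $v$, Stokes' theorem gives the exact identity
\[
\iota^*(\Phi-\Phi')=\frac12\sum_u(\pr_{-u}-\pr_u)H_{e(v,u)}=-\frac12\sum_u\overline{u\,H_{e(v,u)}}=-\frac1\delta\int_v\overline{\bar\partial H}.
\]
Since $Y$ is orthogonal to $\iota H$, the remaining term is bounded by \eqref{eq:interp}. Multiplying by $2n$ gives the claim.
\end{proof}

\subsection{Convergence of resolvents}

Let $\lambda_{n,1}\le\lambda_{n,2}\le\cdots$ be the eigenvalues of $D_n^*D_n$, with $\lambda_{n,j}=\infty$ for $j>\dim\sX_n$.

\begin{prop}\label{prop:res}
Extend $R_n=(1+D_n)^{-1}$ by zero to $\sX$, and let $R=\iota(1+D)^{-1}\iota^*$. Then $\|R_n-R\|\le Cn^{-\eps}$, and
\begin{equation}\label{eq:eig}
\sup_j\Big|\frac1{1+\lambda_{n,j}}-\frac1{1+\lambda_j}\Big|\le Cn^{-\eps}.
\end{equation}
\end{prop}

\begin{proof}
Let $W\in\sX$ be a unit vector and $X=R_nW$. By \eqref{eq:energy}, $\|X\|\le1$ and $\|Y\|\le C\delta^{1/2}$. Let $G$ be a unit vector in $L^2$ and $H=(1+D^*)^{-1}G$. Then $H\in\ell_{-\nu}$ on $\partial\Sigma$, so the boundary term in Lemma \ref{lem:green} vanishes. That lemma and \eqref{eq:interp} give
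\[
\ip W{\iota H}=\ip{X+D_nX}\Phi+O(\delta^{1/2+\eps})=\ip{\iota^*X}{H+D^*H}+O(\delta^\eps).
\]
Thus $\ip{(1+D)^{-1}\iota^*W-\iota^*X}G=O(\delta^\eps)$, uniformly in $W$ and $G$. Together with the bound on $Y$, this proves the first claim.

Now consider the map
\[
Q(A)=A\big(A^*A+(1-A)^*(1-A)\big)^{-1}A^*.
\]
It is Lipschitz on contractions, because the operator being inverted is at least $\frac12$. We have $Q(R_n)=(1+D_n^*D_n)^{-1}\oplus0$ and $Q(R)=\iota(1+D^*D)^{-1}\iota^*$. So \eqref{eq:eig} follows from the min-max principle.
\end{proof}

\subsection{Convergence of RPS operators}

Suppose $\Sigma$ has a cut. Consider the holomorphic spinors with $g\in W^{1,4/3}$ and Riemann boundary values on the walls. The \emph{Hardy space} $\sC_s(\Sigma)$ is the $L^2$ closure of their Cauchy data. We extend $U_n$ to all real $L^2$ functions by first averaging over edges.

\begin{prop}\label{prop:rps}
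The operators $U_n$ are contractions and converge weakly to an antisymmetric operator $U$. Moreover $\sC_s(\Sigma)=\{Uy+iy:y\text{ real}\}$, and the space of all $L^2$ Cauchy data is $\sC_s\oplus\sC_s^\dagger$.
\end{prop}

\begin{proof}
Let $X$ be the solution with input $y$. The vectors $KX$ and $\sh MX$ have disjoint supports, so \eqref{eq:energy} gives
\[
(1-\alpha_c^4)\,n\|Y\|^2+\|U_ny\|^2\le\|y\|^2 .
\]
Let $x_0$ be real, smooth and compactly supported in the open cuts. Extend $x_0\eta$ to a smooth spinor supported away from the walls and the singular vertices. Since $D^*$ is invertible, we can correct the extension by an element of $\Dom D^*$ to make it holomorphic. We get a holomorphic $H\in W^{1,q}$ that lies in $\ell_{-\nu}$ on the walls and has Cauchy data $x_0+iy_0$, for some $y_0$. Lemma \ref{lem:green} gives $\ip{U_ny}{x_0}\to\ip y{y_0}$. Such $x_0$ are dense, so $U_n$ has a weak limit $U$, which is antisymmetric.

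If $x+iy$ is the Cauchy data of a spinor in the definition of $\sC_s$, then \eqref{eq:green} gives $\ip x{x_0}=\ip y{y_0}$. Hence $x=Uy$. Every smooth compactly supported $y$ occurs, by the same correction argument with $D$ in place of $D^*$. This identifies $\sC_s$. The last assertion holds because $U$ is antisymmetric and $1\pm U$ are invertible.
\end{proof}

\section{Partition Functions}

In this section $\Sigma$ has no cuts.

\subsection{The continuum heat trace}

Let $\Theta(\tau)=\Tr e^{-\tau D^*D}$. The group $e^{tB}$ propagates with unit speed, and $e^{-\tau D^*D}$ is a Gaussian average of this group. As in \cite{CGT}, it follows that the trace of $e^{-\tau D^*D}$ over a region depends only on a fixed neighbourhood of the region, up to an error $O(\tau^\infty)$ as $\tau\to0$. The next lemma is a standard cone calculation in the manner of \cite{Che}.

\begin{lem}\label{lem:heat}
As $\tau\to0$, we have $\Theta(\tau)=\frac{|\Sigma|}{2\pi\tau}+\sum_p\zeta_p+O(\tau^\infty)$.
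\end{lem}

\begin{proof}
In the plane, $D^*D=-\Delta$ on two real components, so the trace density is $1/(2\pi\tau)$. In a half-plane, one component satisfies Dirichlet and the other Neumann conditions, so the density is the same. It remains to treat an infinite sector or cone with $a_p=a$.

In polar coordinates $z=re^{i\vartheta}$ on a sector, write $G=z^{-1/2}e^{i\pi/4}A(r)e^{i\mu\vartheta}$ with $A$ real. The boundary conditions require $\mu\in a^{-1}(\bZ+\frac12)$. The operator $D$ sends the mode $\mu$ to the mode $-\mu$, and acts on $A\in L^2(\mathrm dr)$ by $\partial_r-\mu/r$, up to a phase. The domain excludes the behaviour $r^{-|\mu|}$ at the tip, both for $A$ and for its image. So $D^*D$ is the direct sum of the Bessel operators of orders $\mu_k\pm\frac12$, where $\mu_k=(k+\frac12)/a$ and $k\ge0$. On a cone the same holds with $A$ complex, so each order occurs twice.

The heat trace of the Bessel operator of order $b$ over $r<r_1$ is $\frac12\int_0^{r_1^2/2\tau}e^{-x}I_b(x)\ud x$. Put
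\[
S(x)=e^{-x}\sum_k\big(I_{\mu_k-1/2}(x)+I_{\mu_k+1/2}(x)\big).
\]
By locality and scaling, $S(x)-a$ decays faster than any power of $x$, and the constant $a$ accounts for the area term. The formula $\int_0^\infty e^{-x\cosh u}I_b(x)\ud x=e^{-bu}/\sinh u$ gives
\[
\int_0^\infty(S(x)-a)\ud x=\lim_{u\to0}\Big(\frac1{2\sinh\frac u2\sinh\frac u{2a}}-\frac a{2\sinh^2\frac u2}\Big)=\frac1{12}\Big(a-\frac1a\Big).
\]
A cone contributes this amount and a sector half of it, in agreement with \eqref{eq:zeta}.
\end{proof}

Write $\zeta=\sum_p\zeta_p$, and let $\gamma_E$ be Euler's constant. By the Mellin transform, the zeta-regularized determinant satisfies
\begin{equation}\label{eq:zetadet}
\exp\Big(-\int_{\tau_0}^\infty\Theta(\tau)\frac{\mathrm d\tau}\tau\Big)=\det(D^*D)\,\exp\Big(-\frac{|\Sigma|}{2\pi\tau_0}+\zeta\,(\log\tau_0+\gamma_E)+O(\tau_0^\infty)\Big).
\end{equation}

\subsection{Asymptotics of determinants}\label{sub:det}

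\begin{thm}\label{thm:Z}
There are constants $\mathsf f,\mathsf g,\kappa_p$ such that for every $\Sigma$ without cuts and every $s$,
\[
Z_{s,n}(\Sigma)/N_n(\Sigma)=\mathcal Z_s(\Sigma)+O(n^{-\eps}).
\]
Consequently $Z_n(\Sigma)/N_n(\Sigma)=m_\Sigma\Av_s[\epsilon_s\mathcal Z_s(\Sigma)]+O(n^{-\eps})$.
\end{thm}

\begin{proof}
The second claim follows from the first and Theorem \ref{thm:exact}. By Proposition \ref{prop:gauss}, $Z_{s,n}=(\det K^*K)^{1/4}$, and
\begin{equation}\label{eq:logdet}
\log\det K^*K=\int_0^\infty\big(4n^2|\Sigma|e^{-t}-\Tr e^{-tK^*K}\big)\frac{\mathrm dt}t .
\end{equation}
We split this integral at $t_n=4n^2\tau_n$, where $\tau_n=n^{-b}$ and $b>0$ is small.

\emph{Large times.} Let $\Theta_n(\tau)=\Tr e^{-\tau D_n^*D_n}$, and let $\eps_0$ be the exponent in \eqref{eq:eig}. For $j>n^{\eps_0/2}$, Lemma \ref{lem:dirac} and \eqref{eq:eig} give $\lambda_j,\lambda_{n,j}\ge n^{2b}$, provided $b$ is small enough. Only $O(n^2)$ of the $\lambda_{n,j}$ are finite. So these indices contribute $O(n^{-\infty})$ to both heat traces when $\tau\ge\tau_n$.

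For $\tau\le1$, the function $e^{-\tau\lambda}$ is Lipschitz in $1/(1+\lambda)$ with constant $C/\tau$. The function $\exp(-\int_1^\infty e^{-\tau\lambda}\,\mathrm d\tau/\tau)$ is also Lipschitz in $1/(1+\lambda)$, and takes values in $[0,1]$. Applying \eqref{eq:eig} to the remaining indices, with $b\le\eps_0/4$, we get
\begin{gather}
\Theta_n(\tau)=\Theta(\tau)+O(n^{-\eps})\qquad(\tau_n\le\tau\le1),\label{eq:theta1}\\
\exp\Big(-\int_1^\infty\Theta_n\frac{\mathrm d\tau}\tau\Big)=\exp\Big(-\int_1^\infty\Theta\frac{\mathrm d\tau}\tau\Big)+O(n^{-\eps}).\nonumber
\end{gather}
By \eqref{eq:zetadet}, the exponential of the part $t>t_n$ of \eqref{eq:logdet} is therefore
\begin{equation}\label{eq:large}
\big(\det D^*D+O(n^{-\eps})\big)\exp\Big(-\frac{2n^2|\Sigma|}{\pi t_n}+\zeta\,(\log\tau_n+\gamma_E)\Big).
\end{equation}

\emph{Locality.} The operator $K^*K$ has spectrum in $[0,4]$ and couples only equal or adjacent faces. We use the Chebyshev expansion (compare \cite{Car})
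\[
e^{-tK^*K}=\sum_{k\ge0}p_k(t)\,\mathsf T_k(1-\tfrac12K^*K).
\]
Here $p_k(t)$ is the probability that a rate one simple random walk on $\bZ$ is at distance $k$ from its starting point at time $2t$.

The diagonal block of $\mathsf T_k(1-\frac12K^*K)$ at a face has norm at most $1$ and depends only on the ball of radius $k$ around that face. For $k\le n/10$, such a ball lies in a plane, a half-plane, a cone or a sector, where the spin structure is unique. Hence
\[
\Tr\mathsf T_k(1-\tfrac12K^*K)=n^2|\Sigma|\,c_k^0+n|\partial\Sigma|\,c_k^1+\sum_pc_k^p\qquad(k\le n/10).
\]
The number $c_k^0$ is the trace per face in the plane. The number $c_k^1$ is the correction per boundary edge in the half-plane, and $c_k^p$ is the remaining correction in the infinite cone or sector at $p$. They do not depend on $\Sigma$, $s$ or $n$, and they are $O(1+k^2)$.

Put $h_\bullet(t)=\sum_kp_k(t)c_k^\bullet$. Then $h_0(0)=4$ and $h_1(0)=h_p(0)=0$. The tail bound for the walk gives
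\begin{equation}\label{eq:local}
\Tr e^{-tK^*K}=n^2|\Sigma|h_0(t)+n|\partial\Sigma|h_1(t)+\sum_ph_p(t)+O(tn^{-\infty})\qquad(t\le2t_n).
\end{equation}

\emph{Decay of the local terms.} For large $t$, choose an integer $m\asymp t^{1/(2-b)}$ with $t_m\le t\le2t_m$. At mesh $1/m$, both \eqref{eq:theta1} and \eqref{eq:local} apply. With Lemma \ref{lem:heat} they give
\[
m^2|\Sigma|\Big(h_0(t)-\frac2{\pi t}\Big)+m|\partial\Sigma|h_1(t)+\sum_p\big(h_p(t)-\zeta_p\big)=O(m^{-\eps}).
\]
Apply this in turn to a torus, a cylinder, a square, and the surfaces formed by several tiles around one interior or boundary vertex. In the last family, all other singular vertices are right-angled corners. Only finitely many surfaces are needed for a given $\Sigma$, so one $b$ serves for all of them. We obtain
\begin{equation}\label{eq:decay}
h_0(t)-\frac2{\pi t}=O(m^{-2-\eps}),\qquad h_1(t)=O(m^{-1-\eps}),\qquad h_p(t)-\zeta_p=O(m^{-\eps}).
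\end{equation}

\emph{Small times.} By \eqref{eq:decay}, the following integrals converge:
\[
4\mathsf f=\int_0^\infty(4e^{-t}-h_0)\frac{\mathrm dt}t,\qquad4\mathsf g=-\int_0^\infty h_1\frac{\mathrm dt}t,\qquad C_p=\int_0^\infty(h_p-\zeta_p\mathbf 1_{t>1})\frac{\mathrm dt}t .
\]
By \eqref{eq:local} and \eqref{eq:decay}, the part $t<t_n$ of \eqref{eq:logdet} equals
\[
n^2|\Sigma|\Big(4\mathsf f+\frac2{\pi t_n}\Big)+4\mathsf g\,n|\partial\Sigma|-\zeta\log t_n-\sum_pC_p+O(n^{-\eps}).
\]
Combine this with \eqref{eq:large}, use $t_n/\tau_n=4n^2$, and take the fourth root. The theorem follows, with $4\log\kappa_p=\zeta_p(\gamma_E-\log4)-C_p$.
\end{proof}

\subsection{Conformal invariance of ratios}

The definition of $D$ makes sense for any conformal factor $\rho$ that is smooth and positive apart from finitely many singularities of the form $|w|^{a-1}$ with $a>0$. The kernel of $D$ does not depend on $\rho$. We adapt the usual variational proof of the anomaly formula.

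\begin{prop}\label{prop:conf}
If $D_s$ and $D_{s'}$ are invertible, then $\mathcal Z_s/\mathcal Z_{s'}$ is the same for all flat conical or smooth metrics in a conformal class.
\end{prop}

\begin{proof}
Join two such metrics by $\rho_t=\rho_0e^{t\varphi}$, $0\le t\le1$. The function $\varphi$ has at worst logarithmic singularities. The eigenvalue bound and the $L^4$ bound from the proof of Lemma \ref{lem:dirac} hold uniformly in $t$. In particular, a unit eigenvector $G_j$ satisfies $|\ip{\varphi G_j}{G_j}|\le C(1+\lambda_j)$.

The two spin structures agree on discs, and every point has a neighbourhood of a fixed radius contained in a disc, in all the metrics $\rho_t$. By finite propagation speed, both $\Theta_s-\Theta_{s'}$ and
\[
d(\tau)=\Tr\big(\varphi\,e^{-\tau D_s^*D_s}\big)-\Tr\big(\varphi\,e^{-\tau D_{s'}^*D_{s'}}\big)
\]
are $O(\tau^\infty)$ as $\tau\to0$, uniformly in $t$. At the two endpoints we therefore have
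\[
4\log\frac{\mathcal Z_s}{\mathcal Z_{s'}}=-\int_0^\infty(\Theta_s-\Theta_{s'})\frac{\mathrm d\tau}\tau .
\]

The inverse of $B$ in the metric $\rho_t$ is unitarily equivalent to $\rho_t^{1/2}B_0^{-1}\rho_t^{1/2}$. This is an analytic family of compact skew-adjoint operators, since $\rho_t^{1/2}$ is analytic in $L^4$ and $B_0^{-1}$ maps $L^{4/3}$ to $L^4$. So the eigenvalues are piecewise analytic and bounded away from zero, and $\partial_t\lambda_j=-2\lambda_j\ip{\varphi G_j}{G_j}$.

The bounds above allow termwise differentiation, which gives $\partial_t(\Theta_s-\Theta_{s'})=-2\tau d'(\tau)$. The $t$-derivative of $-\int_{\tau_1}^{\tau_2}(\Theta_s-\Theta_{s'})\,\mathrm d\tau/\tau$ is thus $2d(\tau_2)-2d(\tau_1)$. This tends to zero uniformly in $t$ as $\tau_1\to0$ and $\tau_2\to\infty$.
\end{proof}

\begin{cor}\label{cor:theta}
Let $\Sigma$ be closed of positive genus, and let $\theta_s$ be the Riemann theta constant with characteristic $s$. Then
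\[
\frac{Z_{s,n}}{\sum_{s'}Z_{s',n}}=\frac{|\theta_s|}{\sum_{s'}|\theta_{s'}|}+O(n^{-\eps}).
\]
\end{cor}

\begin{proof}
For a smooth metric, the determinant of the complex operator $\bar\partial_s^*\bar\partial_s$ is $|\theta_s|^2$ times a positive factor independent of $s$ \cite{AMV,Fay}. Each of its eigenvalues occurs twice in our real Hilbert space, so $\mathcal Z_s$ is proportional to $|\theta_s|$. The theta constants do not all vanish. Apply Proposition \ref{prop:conf} and Theorem \ref{thm:Z}.
\end{proof}

\section{Scaling Limit of Transfer Operators}\label{sec:limit}

\subsection{State spaces}

For a cut with a given holonomy, take the fermionic Fock space with vacuum $\Omega$, creation operators $\phi(f_k)$ and annihilation operators $\phi(f_k^\dagger)$. By linearity and continuity, $\phi(f)$ is defined for all $f\in L^2$ and satisfies \eqref{eq:car}. Let $\mathsf H^0=\sum_k\mu_k\phi(f_k)\phi(f_k^\dagger)$. For several cuts we use the graded tensor product.

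Define an isometry $I_n$ from the lattice exterior algebra to the Fock space by
\[
I_n\,\phi(f_{n,k_1})\cdots\phi(f_{n,k_r})\Omega_n=\phi(f_{k_1})\cdots\phi(f_{k_r})\Omega .
\]
The sign of $\Omega_n$ is fixed in Proposition \ref{prop:states}. Since $\Omega_n$ is even, $I_n$ preserves parity, and so it extends to several cuts.

For a circle, let $\sH(c)$ be the sum of the even parts of the two Fock spaces. For an interval, let it be the even or the odd part, according to whether the labels agree. Then $J_n=I_nj$ is an isometry from $\sS_n(c)$ to $\sH(c)$.

Let $N_n(c)$ be the factor \eqref{eq:N} for one row of tiles over $c$. By \eqref{eq:row},
\[
\widehat\fV_n:=N_n(c)^{-1}I_n\fV^nI_n^*=\vartheta_n\Gamma_n,\qquad\vartheta_n=\Lambda_n^n/N_n(c),
\]
where $\Gamma_n$ is diagonal in the Fock basis. By Lemma \ref{lem:modes}, and because the $\omega_{n,k}$ increase with $k$, the operator $\Gamma_n$ converges in norm to the compact operator $e^{-\mathsf H^0}$. The trace of $V^n$ is the partition function of a torus or a cylinder. So Theorem \ref{thm:Z} gives
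\begin{equation}\label{eq:trace}
\Tr V^n\le CN_n(c),\qquad\vartheta_n\le C .
\end{equation}

\subsection{Convergence of Gaussian states}

Write $\widehat\Psi_n(\Sigma)=I_n\Psi_{s,n}(\Sigma)/N_n(\Sigma)$.

\begin{lem}\label{lem:compact}
Let $\Sigma$ have at least one cut. The sequence $\widehat\Psi_n(\Sigma)$ is bounded. If $\Sigma$ is collared, it is precompact, and its limit points are annihilated by $\phi(f)$ for all $f\in\sC_s(\Sigma)$. The vectors with this property form a space of dimension at most one.
\end{lem}

\begin{proof}
Let $\Sigma^d$ be the double of $\Sigma$ along its cuts, so that $N_n(\Sigma^d)=N_n(\Sigma)^2$. By Proposition \ref{prop:gauss}(1), $\|\Psi_s\|^2$ is at most the sum of $\alpha_c^{|\gamma|}$ over all closed contours in $\Sigma^d$. As in Theorem \ref{thm:exact}, the sum over the homology class of $\gamma_0$ is $\Av_{s'}[w_{s'}(\gamma_0)Z_{s'}(\Sigma^d)]$. There are as many classes as spin structures, so $\|\Psi_s\|^2\le\sum_{s'}Z_{s'}(\Sigma^d)$. Theorem \ref{thm:Z} now gives boundedness.

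If $\Sigma$ is collared, then $\widehat\Psi_n(\Sigma)=(\bigotimes_c\widehat\fV_n)\widehat\Psi_n(\Sigma^\circ)$. Precompactness follows from \eqref{eq:trace} and the convergence of $\Gamma_n$.

Let $f=Uy+iy\in\sC_s$. Let $g_n=U_ny+iy_n$, where $y_n$ is the edge average of $y$. Proposition \ref{prop:gauss}(2) gives $\phi(\tilde g_n)\widehat\Psi_n=0$, where $\tilde g_n$ has the same coefficients in the basis $(f_k,f_k^\dagger)$ as $g_n$ has in $(f_{n,k},f_{n,k}^\dagger)$. By Proposition \ref{prop:rps} and Lemma \ref{lem:modes}, $\tilde g_n\to f$ weakly. Hence $\phi(\tilde g_n)\to\phi(f)$ in the weak operator topology. So $\phi(f)$ annihilates every norm limit point.

Finally, suppose $\Psi$ and $\Psi'$ are orthonormal and both annihilated by $\phi(\sC_s)$. By Proposition \ref{prop:rps}, each $\phi(f)$ has the form $\phi(g)+\phi(g')^*$ with $g,g'\in\sC_s$. Normal ordering then shows that $\ip{\Psi'}{A\Psi}=0$ for every polynomial $A$ in the $\phi(f)$. This contradicts the irreducibility of the Fock representation.
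\end{proof}

The \emph{cap} of a cut $c$ is the rectangle or cylinder of height $2$ whose top is $c$ and whose other sides are walls. It is collared, and its state is $\fV^{2n}1$. Let $\Sigma^+$ be $\Sigma$ with a cap glued to every cut.

\begin{prop}\label{prop:states}
The signs of the $\Omega_n$ can be chosen, for each type of cut and each holonomy, so that the following hold.
\begin{enumerate}
\item The normalized state of the cap converges to a vector $\chi_c\ne0$.
\item $\widehat\fV_n\to e^{-\mathsf H_c}$ in norm, where $\mathsf H_c=E_c+\mathsf H^0$ for a constant $E_c$ depending on the holonomy.
\item If $\Sigma$ is collared and has a cut, then $\widehat\Psi_n(\Sigma)$ converges in norm. The limit is the unique vector $\Psi_s^\infty(\Sigma)$ such that
\begin{equation}\label{eq:char}
\phi(f)\Psi_s^\infty=0\ \text{ for all }f\in\sC_s(\Sigma),\qquad\Big\langle\bigotimes_c\chi_c,\Psi_s^\infty\Big\rangle=\mathcal Z_s(\Sigma^+).
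\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $\chi_n$ be the normalized state of the cap. Since $\fV$ is symmetric, $\|\chi_n\|^2$ equals $Z_{s,n}/N_n$ for a rectangle or cylinder of height $4$. This has a positive limit, by Theorem \ref{thm:Z} and Lemma \ref{lem:dirac}. By Lemma \ref{lem:compact}, the sequence is precompact and its limit points are of the form $\pm\chi_c$ for one vector $\chi_c\neq0$. Choose the sign of $\Omega_n$ so that $\ip{\chi_n}{\chi_c}\ge0$. This proves (1).

In the same way, $\ip{\chi_n}{\widehat\fV_n\chi_n}=\vartheta_n\ip{\chi_n}{\Gamma_n\chi_n}$ is $Z_{s,n}/N_n$ for height $5$, and has a positive limit. So $\vartheta_n$ converges to a positive number $e^{-E_c}$. This proves (2).

For (3), the symmetry of $\fV$ gives
\[
\Big\langle\bigotimes_c\chi_n,\widehat\Psi_n(\Sigma)\Big\rangle=\frac{Z_{s,n}(\Sigma^+)}{N_n(\Sigma^+)}\longrightarrow\mathcal Z_s(\Sigma^+).
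\]
The limit is positive because $\Sigma^+$ has a boundary. Every limit point therefore satisfies \eqref{eq:char}. By Lemma \ref{lem:compact} there is exactly one such vector.
\end{proof}

\subsection{Trace norm convergence and gluing}

\begin{thm}\label{thm:main}
For every collared square-tiled surface $\Sigma$, the operators $N_n(\Sigma)^{-1}J_nT_n(\Sigma)J_n^*$ converge in trace norm to an operator
\[
T(\Sigma):\bigotimes_{c\ \mathrm{incoming}}\sH(c)\to\bigotimes_{c\ \mathrm{outgoing}}\sH(c).
\]
The limits have the following properties.
\begin{enumerate}
\item If $\Sigma$ has at least one cut, all its cuts are outgoing, and $r$ of them are circles, then $T(\Sigma)=2^{r/2}\Av_s[\epsilon_s\,\varpi\,\Psi_s^\infty(\Sigma)]$. Here $\varpi$ is the projection onto $\bigotimes\sH(c)$.
\item A rectangle or cylinder of height $t$ over $c$ gives $e^{-t\mathsf H_c}$.
\item Gluing an outgoing cut to an incoming cut of the same type corresponds to the partial trace over $\sH(c)$. The mirror image of $\Sigma$, with incoming and outgoing cuts exchanged, gives $T(\Sigma)^*$.
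\item If a conformal equivalence $\Sigma\to\Sigma'$ preserves the labels and the parametrized cuts, then $T(\Sigma')=\kappa\,T(\Sigma)$ with $\kappa>0$. Here $\kappa=\mathcal Z_s(\Sigma'^+)/\mathcal Z_s(\Sigma^+)$ for any $s$ with $\mathcal Z_s(\Sigma^+)\ne0$.
\end{enumerate}
\end{thm}

\begin{proof}
If there are no cuts, convergence is Theorem \ref{thm:Z}. If all cuts are outgoing, norm convergence and (1) follow from Theorem \ref{thm:exact} and Proposition \ref{prop:states}(3). Property (2) follows from Proposition \ref{prop:states}(2).

Turning an incoming cut into an outgoing one reverses its parametrization. Let $r_n$ be the unitary map on spin configurations induced by $x\mapsto L-x$. Consider the rectangle or cylinder of height $3$ with both cuts outgoing. Its vector is the matrix of $r_nV^{3n}$, and converges after normalization. Hence $J_nr_nJ_n^*e^{-3\mathsf H_c}$ converges in norm. Since $e^{-3\mathsf H_c}$ has dense range, $J_nr_nJ_n^*$ converges strongly. Its adjoint is the same operator for the reversed cut, so it also converges strongly. It follows that $N_n^{-1}J_nT_n(\Sigma)J_n^*$ converges in Hilbert--Schmidt norm, for any choice of incoming cuts.

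Next, factor
\[
T_n(\Sigma)=\Big(\bigotimes_{\mathrm{out}}V^n\Big)\,T_n(\Sigma^\circ)\,\Big(\bigotimes_{\mathrm{in}}V^n\Big).
\]
After normalization, the middle factor is bounded, by Lemma \ref{lem:compact} and Theorem \ref{thm:exact}. The outer factors converge in operator norm, and they have bounded trace by \eqref{eq:trace}. The inequality $\|A\|_2^2\le\|A\|\,\|A\|_1$ shows that they converge in Hilbert--Schmidt norm. So the product is precompact in trace norm, and therefore converges in trace norm.

Both statements in (3) hold on the lattice. They pass to the limit because $J_n$ is an isometry, $N_n$ is multiplicative, and partial traces are continuous in trace norm.

For (4), the equivalence identifies the spin structures, the signs $\epsilon_s$ and the Hardy spaces of $\Sigma$ and $\Sigma'$. Extended by the identity on the caps, it is a conformal equivalence $\Sigma^+\to\Sigma'^+$. By Proposition \ref{prop:conf}, the ratio $\kappa$ does not depend on $s$. Then \eqref{eq:char} gives $\Psi^\infty_s(\Sigma')=\kappa\Psi^\infty_s(\Sigma)$ for every $s$, and (4) follows from (1). If there are no cuts, (4) follows directly from Theorem \ref{thm:Z} and Proposition \ref{prop:conf}.
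\end{proof}

\begin{rem*}
The classical determinants of flat cylinders and tori give $E_c=-\frac\pi{48L}$ for an interval. For a circle they give $-\frac\pi{12L}$ in the Neveu--Schwarz sector and $\frac\pi{6L}$ in the Ramond sector. We have not used these values. They show that $\mathsf H_c$ has the spectrum of $\frac\pi L(L_0-\frac1{48})$ in the Virasoro module of central charge $\frac12$ and weight $0$ or $\frac12$, for an interval. For a circle, it has the spectrum of $\frac{2\pi}L(L_0+\bar L_0-\frac1{24})$ in the sum of the modules of weights $(0,0)$, $(\frac12,\frac12)$ and $(\frac1{16},\frac1{16})$.
\end{rem*}

\begin{thebibliography}{AKPR}

\bibitem[AMV]{AMV} L. Alvarez-Gaum\'e, G. Moore and C. Vafa, Theta functions, modular invariance, and strings. \emph{Comm. Math. Phys.} 106 (1986).

\bibitem[AKPR]{AKPR} T. Ameen, K. Kyt\"ol\"a, S. C. Park and D. Radnell, Slit-strip Ising boundary conformal field theory 1: Discrete and continuous function spaces. arXiv:2009.13624.

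\bibitem[AKP]{AKP} T. Ameen, K. Kyt\"ol\"a and S. C. Park, Slit-strip Ising boundary conformal field theory 2: Scaling limits of fusion coefficients. arXiv:2108.05105.

\bibitem[Bax]{Bax} R. J. Baxter, The bulk, surface and corner free energies of the square lattice Ising model. \emph{J. Phys. A} 50 (2017).

\bibitem[CP]{CP} J. Cardy and I. Peschel, Finite-size dependence of the free energy in two-dimensional critical systems. \emph{Nuclear Phys. B} 300 (1988).

\bibitem[Car]{Car} T. K. Carne, A transmutation formula for Markov chains. \emph{Bull. Sci. Math.} 109 (1985).

\bibitem[Che]{Che} J. Cheeger, Spectral geometry of singular Riemannian spaces. \emph{J. Differential Geom.} 18 (1983).

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. \emph{J. Differential Geom.} 17 (1982).

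\bibitem[CCK]{CCK} D. Chelkak, D. Cimasoni and A. Kassel, Revisiting the combinatorics of the 2D Ising model. arXiv:1507.08242.

\bibitem[CHI]{CHI} D. Chelkak, C. Hongler and K. Izyurov, Correlations of primary fields in the critical Ising model. arXiv:2103.10263.

\bibitem[CS]{CS} D. Chelkak and S. Smirnov, Universality in the 2D Ising model and conformal invariance of fermionic observables. \emph{Invent. Math.} 189 (2012).

\bibitem[Cim1]{Cim1} D. Cimasoni, A generalized Kac--Ward formula. \emph{J. Stat. Mech.} (2010).

\bibitem[Cim2]{Cim2} D. Cimasoni, The critical Ising model via Kac--Ward matrices. arXiv:1101.5559.

\bibitem[Cim3]{Cim3} D. Cimasoni, Kac--Ward operators, Kasteleyn operators, and s-holomorphicity on arbitrary surface graphs. \emph{Ann. Inst. Henri Poincar\'e D} 2 (2015).

\bibitem[CM]{CM} R. Costa-Santos and B. M. McCoy, Dimers and the critical Ising model on lattices of genus $>1$. arXiv:hep-th/0109167.

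\bibitem[Fay]{Fay} J. Fay, Kernel functions, analytic torsion, and moduli spaces. \emph{Mem. Amer. Math. Soc.} 96 (1992).

\bibitem[FF]{FF} A. E. Ferdinand and M. E. Fisher, Bounded and inhomogeneous Ising models I. \emph{Phys. Rev.} 185 (1969).

\bibitem[Fin]{Fin} S. Finski, Spanning trees, cycle-rooted spanning forests on discretizations of flat surfaces and analytic torsion. \emph{Math. Z.} 301 (2022).

\bibitem[Gre]{Gre} R. L. Greenblatt, Discrete and zeta-regularized determinants of the Laplacian on polygonal domains with Dirichlet boundary conditions. \emph{J. Math. Phys.} 64 (2023).

\bibitem[HKZ]{HKZ} C. Hongler, K. Kyt\"ol\"a and A. Zahabi, Discrete holomorphicity and Ising model operator formalism. arXiv:1211.7299.

\bibitem[HP]{HP} C. Hongler and D. H. Phong, Hardy spaces and boundary conditions from the Ising model. \emph{Math. Z.} 274 (2013).

\bibitem[IK]{IK} K. Izyurov and M. Khristoforov, Asymptotics of the determinant of discrete Laplacians on triangulated and quadrangulated surfaces. arXiv:2007.08941.

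\bibitem[JP]{JP} C. Johnson and J. Pitk\"aranta, An analysis of the discontinuous Galerkin method for a scalar hyperbolic equation. \emph{Math. Comp.} 46 (1986).

\bibitem[Kau]{Kau} B. Kaufman, Crystal statistics II. \emph{Phys. Rev.} 76 (1949).

\bibitem[Ken]{Ken} R. Kenyon, The asymptotic determinant of the discrete Laplacian. \emph{Acta Math.} 185 (2000).

\bibitem[Lis1]{Lis1} M. Lis, The fermionic observable in the Ising model and the inverse Kac--Ward operator. arXiv:1303.3017.

\bibitem[Lis2]{Lis2} M. Lis, Phase transition free regions in the Ising model via the Kac--Ward operator. arXiv:1306.2253.

\bibitem[Seg]{Seg} G. Segal, The definition of conformal field theory. In \emph{Topology, Geometry and Quantum Field Theory}, Cambridge University Press, 2004.

\bibitem[Ten]{Ten} J. E. Tener, Construction of the unitary free fermion Segal CFT. \emph{Comm. Math. Phys.} 355 (2017).

\end{thebibliography}

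\end{document}
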